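\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Polynomial bounds for Mordell and Shafarevich]{Polynomial bounds for the Mordell and Shafarevich problems over complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix the genus of a complex base curve. We prove that a non-isotrivial curve of genus $g\ge2$ over its function field, with $s$ places of bad reduction, has at most polynomially many rational points in $s$. Previous bounds were exponential. We also prove that the number of semistable families with a prescribed degeneracy locus is polynomial in $s$. Finally, we determine the exponential growth rate of the number of families in the Parshin--Arakelov theorem; in genus $2$ the maximum is $12^{s+o(s)}$. The main step shows that the objects being counted satisfy a differential equation whose order and degree do not depend on $s$.
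\end{abstract}

\maketitle

\section{Introduction}

Throughout, $B$ is a smooth projective complex curve of genus $q$, $K=\C(B)$, and $S\subset B$ is a set of $s$ points. A \emph{family} of genus $g\ge2$ is a relatively minimal fibration of a smooth surface over $B$ with fibres of genus $g$, up to isomorphism over $B$. Equivalently, it is a curve of genus $g$ over $K$.

Parshin \cite{P} and Arakelov \cite{A} proved that only finitely many non-isotrivial families are smooth outside $S$. Manin \cite{M} and Grauert \cite{G} proved that a non-isotrivial family has only finitely many sections. We study how large these finite sets can be.

\subsection*{Previous results}
Let $N(g,q,s)$ be the supremum, over all $(B,S)$, of the number of non-isotrivial families of genus $g$ that are smooth outside $S$. Caporaso \cite{Cap} proved that it is finite. Heier \cite{H1} bounded it by an explicit iterated exponential; see \cite{H2,HT} for later effective bounds, which also cover higher-dimensional fibres. Sharpening Heier's bound is the stated goal of the recent paper \cite{KLW}.

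For rational points, the strongest bounds have the form $|X(K)|\le c(g)^{1+\rho}$, where $\rho$ is the Mordell--Weil rank. They come from the work of Vojta, Dimitrov--Gao--Habegger \cite{DGH}, K\"uhne \cite{Ku} and Yuan \cite{Y1}; see \cite{Y2} for quantitative versions. The general bound for $\rho$ is linear in $q+s$, so these results give a bound exponential in $s$. The uniformity conjecture \cite{CHM,Cap} predicts a bound independent of $s$. To my knowledge, no general subexponential bound was known, even for $K=\C(t)$.

\subsection*{New results}
Below, $c$ depends only on $g$, and $C$ depends only on $g$ and $q$.

\begin{mainthm}\label{A}
A non-isotrivial curve $X/K$ of genus $g\ge2$ with good reduction outside $S$ satisfies
\[ |X(K)|\le C\,(s+2)^{c}. \]
\end{mainthm}

\begin{mainthm}\label{B}
There are at most $C(s+2)^c$ non-isotrivial semistable families of genus $g\ge2$ whose singular fibres lie exactly over $S$. The same bound holds without semistability for families whose geometric generic fibre has no nontrivial automorphism.
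\end{mainthm}

Let $A(g,q)$ be the largest order of $\Aut(X_{\overline K})$, where $X$ is a non-isotrivial curve of genus $g$ over a complex function field $K$ of genus $q$.

\begin{mainthm}\label{Cthm}
Fix $g\ge2$ and $q$, and let $s\to\infty$. The non-isotrivial families of genus $g$ that are smooth outside $S$ fall into at most $e^{o(s)}$ isomorphism classes over $\overline K$, uniformly in $(B,S)$. Moreover,
\[ N(g,q,s)=A(g,q)^{s+o(s)},\qquad 4g+4\le A(g,q)\le 12(g-1). \]
For every $q$ we have $N(2,q,s)=12^{s+o(s)}$ and $N(3,q,s)=24^{s+o(s)}$.
\end{mainthm}

The method also applies to the unit equation, where Evertse's bound \cite{Ev} is $2\cdot7^{2s}$.

\begin{mainthm}\label{D}
For fixed $q$, the equation $u+v=1$ has at most $e^{o(s)}$ solutions in nonconstant $S$-units of $K$.
\end{mainthm}

We do not prove the uniformity conjecture. Our proof uses a compactness argument, so it does not give explicit values for $c$ and $C$.

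\subsection*{Method and sources}
We first show that all maps to the moduli space whose degree is comparable to $s$ satisfy one differential equation of bounded order and degree. Such a map is then determined by boundedly many initial values. These values are subject to conditions of degree polynomial in $s$, which gives the count.

The equation exists because the harmonic series diverges. This mechanism goes back to Green--Griffiths \cite{GG}, and in probabilistic form to Demailly \cite{Dem}. A related interpolation appears in the list decoding of Reed--Solomon codes \cite{BCPZZ}. Counting solutions through their initial values is done in that setting by Jeronimo \cite{J}; see also \cite{DA} for counts of solutions of bounded height over function fields.

A single jet differential is not enough when the target has dimension greater than one. We need a new equation on every differential subvariety of positive differential dimension that arises, however singular it is. The main new device is an auxiliary polynomial that is nearly homogeneous in many coordinate systems at once. We construct it with Siegel's lemma.

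\section{The general counting theorem}

Fix a smooth projective variety $Y$ of dimension $d$, a simple normal crossings divisor $D$, and a finite group $G$ acting on $(Y,D)$, not necessarily faithfully. Assume that each component of $D$ is equal to or disjoint from each of its translates. Put $Y^\circ=Y\setminus D$. Fix an embedding $Y/G\subset\PP^M$, and let $\mathcal L$ be the pullback of $\mathcal O(1)$ to $Y$. We assume the following positivity.

\begin{enumerate}
\item[(P)] There is $\varepsilon>0$ such that, for every morphism $x$ from a smooth projective curve to $Y$ with image not in $D$, every nonzero quotient bundle of $x^*\Omega_Y(\log D)$ has degree at least $\varepsilon\deg x^*\mathcal L$.
\end{enumerate}

A \emph{$G$-map} is a point $x\in Y^\circ(\overline K)$ whose image in $Y/G$ is a nonconstant $K$-point, that is, a nonconstant morphism $\varphi_x:B\to Y/G$. Put $\deg x=\deg\varphi_x^*\mathcal O(1)$. The Galois conjugates of $x$ lie in $Gx$, so $K(x)/K$ is Galois of degree at most $|G|$. We also view $x$ as a morphism $B_x\to Y$, where $B_x$ is the curve with function field $K(x)$. The \emph{bad set} $S(x)\subset B$ consists of the points over which $B_x$ ramifies or $x$ meets $D$.

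All constants from now on may depend on $(Y,D,G,\mathcal L)$.

\begin{theorem}\label{main}
Assume \textup{(P)}.
\begin{enumerate}
\item For each $\eta>0$, at most $C(\eta,q)(s+2)^{c(\eta)}$ $G$-maps have $S(x)\subset S$ and $\deg x\ge\eta s$.
\item At most $C(q)(s+2)^c$ $G$-maps have $S(x)=S$.
\item For fixed $q$, at most $e^{o(s)}$ $G$-maps have $S(x)\subset S$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{basic}
Every $G$-map satisfies $\varepsilon\deg x\le 2q-2+|S(x)|$ and $|S(x)|\le C\deg x$. There are at most countably many $G$-maps with $S(x)\subset S$.
\end{lemma}

\begin{proof}
Let $S'\subset B_x$ be the reduced preimage of $S(x)$. The differential of $x$ is a nonzero map $x^*\Omega_Y(\log D)\to\Omega_{B_x}(S')$. Its target has degree $[K(x):K](2q-2+|S(x)|)$, so (P) gives the first inequality.

At a ramification point of $B_x$, a nontrivial inertia element sends $x$ to some $\gamma x\ne x$. So this point maps into the fixed locus $Y^\gamma$, while the whole curve does not. The sets $D$ and $Y^\gamma$ are cut out by sections of a fixed power of $\mathcal L$. This gives the second inequality.

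If $S(x)\subset S$, there are finitely many possibilities for the cover $B'=B_x$. Fix one, and let $S'$ now be the preimage of $S$. The nonconstant maps $B'\to Y$ with $x^{-1}(D)\subset S'$ form a countable union of constructible sets. If they are uncountable, there is a nontrivial family $B'\times T\to Y$ of them over a smooth curve $T$. The preimage of $D$ lies in $S'\times T$. Hence differentiation along $T$ gives a nonzero section of $x^*T_Y(-\log D)$ for a general member $x$. Dually, $x^*\Omega_Y(\log D)$ has a quotient line bundle of degree at most $0$, contradicting (P).
\end{proof}

\subsection*{Places and heights}
Let $K'/K$ be finite and let $b$ be a place of $K'$, with ramification index $e_b$. We normalize $\ord_b$ so that its value group on $K$ is $\Z$. We write $\sum_b^*$ for the sum over places with weights $e_b/[K':K]$. Thus $\sum_b^*\ord_bf=0$ for $f\neq0$. Put $\hgt f=\sum_b^*\max(0,-\ord_bf)$. At each $b$ we embed $K'$ in the field of Puiseux series in a uniformizer $\tau$ of $B$. We write $b\mid S$ if $b$ lies over $S$.

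\subsection*{Charts}
Let $\gamma\in G$ and $y\in Y^\gamma$. Then $\gamma$ preserves each component of $D$ through $y$. Since $\gamma$ has finite order, there is a system of parameters $z_1,\dots,z_d$ at $y$ consisting of $\gamma$-eigenfunctions, with $D=\{z_1\cdots z_p=0\}$ near $y$. Choose an affine neighbourhood $W$ of $y$ on which the $z_i$ are regular, the $dz_i$ are a frame, and this equation for $D$ holds. We also require that $W$ map into a standard affine chart of $\PP^M$. Fix finitely many such \emph{charts} $(W,\gamma,z)$ so that, for each $\gamma$, those belonging to $\gamma$ cover $Y^\gamma$.

For a $G$-map $x$, let $U(x)$ be the intersection of the charts containing the point $x\in Y(\overline K)$. There are finitely many possible sets $U$, and all are affine. For each, fix generators $u_1,\dots,u_N$ of $\mathcal O(U)$. We include among them the functions $z_i$ of every chart containing $U$, and affine coordinates of the map $U\to\PP^M$.

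\begin{lemma}\label{local}
Let $S(x)\subset S$ and $U(x)=U$, and let $K'\supset K(x)$ be finite over $K$. For each place $b$ of $K'$ there are a set $T_b\subset\{1,\dots,N\}$ and numbers $\alpha_{b,i}\in|G|^{-1}\Z_{\ge0}$, for $i\in T_b$, such that:
\begin{enumerate}
\item $u_i(x)\in\tau^{\alpha_{b,i}}\C[[\tau]]$;
\item the stalk of $x^*\Omega_Y(\log D)$ at $b$ lies in the lattice spanned by the covectors $\tau^{-\alpha_{b,i}}du_i$, $i\in T_b$;
\item $\alpha_{b,i}=0$ unless $b\mid S$, and $\sum_b^*\sum_i\alpha_{b,i}\le C(s+\deg x)$.
\end{enumerate}
Lattices here are taken over the valuation ring of the Puiseux field.
\end{lemma}

\begin{proof}
The generator of the local monodromy sends $x$ to $\gamma x$ for some $\gamma\in G$. If $b\nmid S$, take $\gamma=1$. The point $x(b)$ is fixed by $\gamma$, so it lies in a chart $(W,\gamma,z)$. Let $T_b$ index the coordinates of this chart.

Each $z_i(x)$ is an eigenvector of the monodromy. It therefore lies in $\tau^{\alpha}\C[[\tau]]$ for some $\alpha\in|G|^{-1}\Z\cap[0,1)$, where we take $\alpha=0$ if $b\nmid S$. Use this exponent for $i>p$, and use $\ord_bz_i(x)$ for $i\le p$. Then (1) and (2) hold. The exponents at $b$ sum to at most $d+\ord_bx^*D$, which gives (3).
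\end{proof}

\section{A differential equation of bounded order and degree}

Choose a nonconstant $t\in K$ of degree at most $q+1$, and let $\partial=d/dt$ act on $\overline K$. Braces denote rings of differential polynomials.

\begin{proposition}\label{ode}
For each $\eta>0$ there is $c$ with the following property. Suppose $s\ge c(q+1)$, fix $U$, and put
\[ \Sigma=\{x:\ S(x)\subset S,\ \deg x\ge\eta s,\ U(x)=U\}. \]
Then there is a nonzero $Q\in\overline K\{T\}$, of order and degree at most $c$, such that $Q(u_i(x))=0$ for all $x\in\Sigma$ and all $i$.
\end{proposition}

The proof occupies this section.

\subsection{Passing to a limit}
Suppose the proposition is false. Then for some $U$ there is a sequence of counterexamples $(B_\nu,S_\nu,t_\nu,\Sigma_\nu)$ with $c=c_\nu\to\infty$. In particular $(q_\nu+1)/s_\nu\to0$. Fix a nonprincipal ultrafilter; ``almost all $\nu$'' refers to it. We usually drop the index $\nu$.

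Let $\cK$ be the subfield of the ultraproduct of the $\overline K_\nu$ consisting of the classes $(f_\nu)$ with $[K_\nu(f_\nu):K_\nu]$ bounded and $\hgt f_\nu=O(s_\nu)$. If $f$ has bounded degree over $K$, Castelnuovo's inequality shows that $K(f)$ has genus $O(\hgt f+q+1)$. Counting zeros and poles of $df$ and $dt$ gives
\begin{equation}\label{htder}
\hgt(\partial f)=O(\hgt f+q+1).
\end{equation}
So $\cK$ is a differential field. By Riemann--Hurwitz, any finitely many of its elements are represented in extensions $K'_\nu/K_\nu$ of bounded degree and of genus $O(s_\nu)$.

By Lemma \ref{basic}, $\deg x\le Cs$ on $\Sigma_\nu$. So the coordinates $u_i$ embed the ultraproduct $\Sigma^*$ of the $\Sigma_\nu$ in $\cK^N$. By the Ritt--Raudenbush theorem \cite[Ch.~VII]{Kap}, the ideal of $\Sigma^*$ in $\cK\{u_1,\dots,u_N\}$ is a finite irredundant intersection of prime differential ideals. Let $\mathfrak p$ be one of them, and let $\Sigma'\subset\Sigma^*$ be the set of points at which $\mathfrak p$ vanishes. By irredundancy, $\mathfrak p$ is the ideal of $\Sigma'$. Let $F$ be the fraction field of $\cK\{u\}/\mathfrak p$.

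We will show that $F$ has finite transcendence degree over $\cK$. This suffices. Each $u_i$ then satisfies a nonzero differential equation modulo each $\mathfrak p$. The product $Q\in\cK\{T\}$ of these equations vanishes on all coordinates of all points of $\Sigma^*$. Its representatives $Q_\nu$ do the same on $\Sigma_\nu$ for almost all $\nu$, a contradiction.

So assume from now on that $F$ has infinite transcendence degree over $\cK$.

\subsection{Coordinate systems}
Let $F_j\subset F$ be generated over $\cK$ by the derivatives of the $u_i$ of order at most $j$. Differentiating algebraic relations shows that $\operatorname{trdeg}(F_j/F_{j-1})$ is nonincreasing. Choose $\mu\ge1$ such that it has a constant value $r$ for $j\ge\mu$. Our assumption says that $r\ge1$.

Put $w_i=\partial^\mu u_i$. Choose $I_0$ so that $(w_i)_{i\in I_0}$ is a transcendence basis of $F_\mu/F_{\mu-1}$. Differentiating minimal polynomials gives $\partial F_\mu\subset F_\mu+\sum_{i\in I_0}F_\mu w_i'$. Therefore
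\[ R=F_\mu[w_i^{(j)}:\ i\in I_0,\ j\ge1] \]
is a differential ring with fraction field $F$. By counting transcendence degrees, it is a polynomial ring in the displayed variables.

Write $w_i'\equiv\sum_{j\in I_0}\theta_{ij}w_j'$ modulo $F_\mu$, with $\theta_{ij}\in F_\mu$. If $\Phi(u)=0$ is an equation of $U\subset\C^N$, differentiating it $\mu+1$ times gives
\begin{equation}\label{tangent}
\sum_i\frac{\partial\Phi}{\partial u_i}\,\theta_{ij}=0\qquad(j\in I_0).
\end{equation}
For a set $I$ of $r$ indices, let $J_I$ be the corresponding maximal minor of $(\theta_{ij})$; thus $J_{I_0}=1$. Call $I$ a \emph{basis} if $J_I\ne0$. For any basis $I$, the ring $R$ is also the polynomial ring over $F_\mu$ in the $w_i^{(j)}$ with $i\in I$ and $j\ge1$. There are derivations $D^I_0$ and $D^I_i$ of $F_\mu$ with
\begin{equation}\label{der}
\partial f=D_0^If+\sum_{i\in I}(D_i^If)\,w_i'\qquad(f\in F_\mu).
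\end{equation}
On $\cK$ we have $D^I_0=\partial$ and $D^I_i=0$.

Let $v$ be the list consisting of all $u_i^{(j)}$ with $j\le\mu$, together with the inverse of one polynomial in them. Choose this polynomial as a common denominator, so that $\cK[v]$ contains all $\theta_{ij}$ and $J_I^{-1}$ and is stable under all these derivations. Remove from $\Sigma'$ the points where the denominator vanishes. The ideal of $\Sigma'$ is still $\mathfrak p$. Elements of the differential ring generated by $\cK[v]$ can now be evaluated at every $x\in\Sigma'$.

By Riemann--Roch, choose $\sigma_\nu\in K_\nu$ of degree $O(s_\nu)$ with a simple zero at each point of $S_\nu$. These functions define $\sigma\in\cK$.

\subsection{Sizes and Siegel's lemma}
Choose a transcendence basis $\xi_1,\dots,\xi_e$ of $F_\mu/\cK$ among the entries of $v$. Choose a primitive element $\zeta$ of $F_\mu/\cK(\xi)$ that is integral over $\cK[\xi]$. Choose $0\neq\Delta\in\cK[\xi]$ with $\Delta v_i\in\cK[\xi,\zeta]$ for all $i$.

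Fix polynomial expressions in $v$ for the $\theta_{ij}$, the $J_I^{\pm1}$, and the images of the $v_i$ under the derivations in \eqref{der}. Fix polynomial expressions in $\xi,\zeta$ for the $\Delta v_i$. Consider the coefficients of all these expressions, of $\Delta$, and of the minimal polynomial of $\zeta$, together with $\sigma'/\sigma$. These finitely many elements of $\cK$ are represented on covers $B'_\nu\to B_\nu$ of bounded degree and genus $O(s)$.

Choose effective divisors $E_\nu$ on $B'_\nu$, of degree $O(s)$ and greater than twice the genus, such that these elements lie in $H^0(E)$ and
\[ \partial H^0(jE)\subset H^0((j+1)E)\qquad(j\ge0). \]
The last condition holds if $E$ is twice an effective divisor that dominates the polar divisor of the vector field $\partial$.

Let $L_j\subset\cK$ be the ultraproduct of the spaces $H^0(jE_\nu)$. Let $\Lambda_j\subset F_\mu$ consist of the polynomials in $v$ of degree at most $j$ with coefficients in $L_j$. Then $\Lambda_i\Lambda_j\subset\Lambda_{i+j}$, and each derivation in \eqref{der} maps $\Lambda_j$ into $\Lambda_{j+C}$.

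\emph{In the rest of this section, $C$ denotes positive integers depending only on the choices made so far. They do not depend on $\nu$, on $x$, or on the parameters $\lambda,k,m,\alpha$ introduced below.}

\begin{lemma}\label{siegel}
Consider finitely many equations $\sum_{j=1}^{V}c_jf_{ij}=0$, where $f_{ij}\in\Lambda_{n_i}$ and $n_i\ge\ell\ge1$. If $C\sum_in_i^{e+1}<V\ell$, there is a nonzero solution with all $c_j\in L_\ell$.
\end{lemma}

\begin{proof}
Multiply the $i$-th equation by $\Delta^{n_i}$, and reduce modulo the monic minimal polynomial of $\zeta$. Each $\Delta^{n_i}f_{ij}$ becomes a polynomial of bounded degree in $\zeta$ and of degree at most $Cn_i$ in $\xi$, with coefficients in $L_{Cn_i}$. So the $i$-th equation is equivalent to at most $Cn_i^e$ equations with coefficients in $L_{Cn_i}$.

At the index $\nu$, each of these imposes at most $Cn_i\deg E$ linear conditions over $\C$ on $H^0(\ell E)^V$. That space has dimension at least $V\ell\deg E/2$. Hence there is a nonzero solution for almost all $\nu$.
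\end{proof}

\subsection{Most monomials are balanced}
Let $\lambda,k,m$ be positive integers, to be chosen large in that order. Put
\[ H_k=\sum_{j=1}^k\frac1j,\qquad k'=rk+1,\qquad n=\Big\lfloor\frac{mH_k}{k'}\Big\rfloor,\qquad \ell=\Big\lceil\frac{\lambda m}{k'}\Big\rceil. \]
For a basis $I$ and a multi-index $a=(a_{ij})_{i\in I,\ 1\le j\le k}$, write
\[ w_I^a=\prod(w_i^{(j)})^{a_{ij}},\qquad \wt a=\sum ja_{ij},\qquad |a|_i=\sum_ja_{ij},\qquad |a|=\sum_i|a|_i. \]
Let $\cA$ be the set of $a$ with $\wt a\le m$; we use the same letter for every $I$. For $a\in\cA$ define
\[ \dev a=(m-\wt a)+\sum_{i\in I}\big||a|_i-n\big|. \]
Call $a$ \emph{balanced} if $\dev a\le\ell$.

\begin{lemma}\label{moment}
For each integer $p\ge1$ there is $C_p$, depending only on $p$ and $r$, such that for all $\lambda$ and $k$ and all sufficiently large $m$,
\[ \frac1{|\cA|}\sum_{a\in\cA}\Big(\frac{\dev a}{\ell}\Big)^p\le C_p\lambda^{-p}. \]
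\end{lemma}

\begin{proof}
Let $a$ be uniform in $\cA$. As $m\to\infty$, the vector with entries $1-\wt a/m$ and $ja_{ij}/m$ becomes uniform on the standard simplex with $k'$ vertices. This is the law of $(X_0/T,(X_{ij}/T))$, where the $X$'s are independent exponential variables of mean one and $T$ is their sum. Recall that $T$ is independent of this normalized vector.

Thus the moments of $k'\dev a/m$ tend to those of a variable $Z$, independent of $T$, with
\[ Z\cdot T/k'=X_0+\sum_i|Z_i|,\qquad Z_i=\sum_jX_{ij}/j-H_kT/k'. \]
Each $Z_i$ is a linear form in the $X$'s. Its coefficient vector is obtained from $(1,\frac12,\dots,\frac1k,0,\dots,0)$ by subtracting the mean. So the coefficients have sum $0$, and their squares have sum at most $2$. Hence $Z_i$ has mean zero, and for $j\ge2$ its $j$-th cumulant is at most $(j-1)!\,2^{j/2}$ in absolute value. All moments of $ZT/k'$ are therefore bounded independently of $k$.

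By Jensen's inequality, $\mathbb E[(T/k')^p]\ge1$. Independence now bounds $\mathbb E[Z^p]$, and the lemma follows.
\end{proof}

\subsection{Changing coordinates}
Say that $P\in R$ is \emph{$I$-balanced with constant $C$} if
\begin{equation}\label{bal}
P=J_I^{-n}\sum_{a\text{ balanced}}p_a\,w_I^a,\qquad p_a\in\Lambda_{C\ell}.
\end{equation}

\begin{lemma}\label{exchange}
Let the bases $I$ and $I'$ differ in one element, and let $P$ be $I$-balanced with constant $C$. Only monomials $w_{I'}^{a'}$ with $a'\in\cA$ occur in $P$. The coefficient of $w_{I'}^{a'}$ lies in $J_{I'}^{-n}\Lambda_{C'(\ell+\dev a')}$, where $C'$ depends only on $C$ and the fixed data.
\end{lemma}

\begin{proof}
Write $I=I_1\cup\{i\}$ and $I'=I_1\cup\{i'\}$. Induction on $j$ using \eqref{der} gives
\begin{equation}\label{faa}
w_i^{(j)}=\sum_{\wt f\le j}c_f\,w_{I'}^f,\qquad c_f\in\Lambda_{1+C(|f|+j-\wt f)}.
\end{equation}
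Indeed, differentiating a coefficient increases $|f|+j-\wt f$ by one, while differentiating a monomial leaves it unchanged. The coefficient of $w_{i'}^{(j)}$ is $J:=D^{I'}_{i'}w_i=\pm J_I/J_{I'}$, and $J^{\pm1}\in\Lambda_C$.

Define the \emph{level} of a monomial with exponent $f$, in either coordinate system, to be $|f|+\sum_{h\in I_1}|f|_h-2\wt f$. Levels add under multiplication. The level of $w_{I'}^f$ exceeds that of $w_i^{(j)}$ by
\[ \delta(f)=|f|-1+\sum_{h\in I_1}|f|_h+2(j-\wt f). \]
This is $0$ for the term $w_{i'}^{(j)}$. It is at least $1$ for every other term of \eqref{faa}, including the constant term. Also $|f|+j-\wt f\le\delta(f)+1$. Hence $c_f\in J\Lambda_{C\delta(f)}$ for every $f$.

Multiply these expansions. The coefficient of $w_{I'}^{a'}$ in $w_I^a$ vanishes unless $a'\in\cA$. It lies in $J^{|a|_i}\Lambda_{C\delta}$, where $\delta$ is the difference of the two levels. We have
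\[ \delta\le2(\dev a+\dev a'),\qquad J^{|a|_i-n}\in\Lambda_{C\dev a},\qquad J_I^{-n}J^n=\pm J_{I'}^{-n}. \]
Since $\dev a\le\ell$, the lemma follows.
\end{proof}

We also need twisted coordinates, for use at the places over $S$. Let $I$ be a basis and let $0\ne\alpha\in(|G|^{-1}\Z_{\ge0})^I$. Put $|\alpha|=\sum\alpha_i$ and
\[ \nabla_i=\partial-\alpha_i\sigma'/\sigma,\qquad \widetilde w_{ij}=\nabla_i^{\mu+j}u_i\quad(i\in I,\ j\ge1). \]
This is a triangular change of the variables of $R$. Give $\widetilde w_{ij}$ weight $j$. Leibniz's rule reads
\begin{equation}\label{leib}
w_i^{(j)}=\sum_{p=0}^{\mu+j}\binom{\mu+j}{p}\beta_{ip}\,\nabla_i^{\mu+j-p}u_i,\qquad \beta_{ip}=\sigma^{-\alpha_i}\partial^p(\sigma^{\alpha_i}).
\end{equation}
The recursion $\beta_{i,p+1}=\partial\beta_{ip}+\alpha_i(\sigma'/\sigma)\beta_{ip}$ shows that $\beta_{ip}\in L_p$. For $p\ge j$ the factor $\nabla_i^{\mu+j-p}u_i$ lies in $\Lambda_\mu$. So the $p$-th term lowers the weight by $\min(p,j)$, and
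\begin{equation}\label{drop}
p\le(\mu+1)\min(p,j).
\end{equation}
Multiplying out, we obtain
\begin{equation}\label{twist}
w_I^a=\sum_{a'}c_{aa'}\,\widetilde w^{a'},\qquad \wt a'\le\wt a,\qquad c_{aa'}\in\Lambda_{C(\wt a-\wt a')}.
\end{equation}
In particular, if $P$ is $I$-balanced, its coefficient of $\widetilde w^{a'}$ lies in $J_I^{-n}\Lambda_{C(\ell+\dev a')}$.

\subsection{The auxiliary polynomial}

\begin{lemma}\label{aux}
There are $C$ and $\lambda$ such that, for every $k$ and all sufficiently large $m$, some nonzero $P\in R$ has the following properties.
\begin{enumerate}
\item $P$ is $I$-balanced with constant $C$ for every basis $I$.
\item For every $I$ and $\alpha\neq0$, every monomial $\widetilde w^{a'}$ occurring in $P$ satisfies $m-\wt a'\le\ell(1+|\alpha|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We look for $P$ of the form
\[ P=\sum_{a\text{ balanced}}\ \sum_{|f|\le\ell}c_{af}\,\xi^fw_{I_0}^a,\qquad c_{af}\in L_\ell. \]
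The elements $\xi^fw_{I_0}^a$ are linearly independent over $\cK$. For large $\lambda$, Lemma \ref{moment} shows that at least half of $\cA$ is balanced. So there are $V\ge|\cA|\ell^e/(2\,e!)$ unknowns.

Any two bases are joined by a sequence of single exchanges. Choose a spanning tree of the exchange graph, rooted at $I_0$. Define $P_{I_0}=P$. For an edge from $I$ to its child $I'$, define $P_{I'}$ by expanding $P_I$ in the coordinates $I'$ and deleting the unbalanced monomials. Each $P_I$ depends linearly on $P$. The tree has bounded depth, so by Lemma \ref{exchange} each $P_I$ is $I$-balanced with a uniform constant. Impose two kinds of linear conditions:
\begin{itemize}
\item on each edge, all deleted coefficients vanish;
\item for each $I$ and $\alpha\ne0$, the coefficient of $\widetilde w^{a'}$ in $P_I$ vanishes whenever $m-\wt a'>\ell(1+|\alpha|)$.
\end{itemize}
These conditions give $P_I=P$ for all $I$, and hence (1) and (2).

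An exponent $a'$ occurs in a condition only if $\dev a'>\ell$. It occurs in at most $C(\dev a'/\ell)^r$ conditions, because a condition of the second kind requires $|\alpha|<\dev a'/\ell$. After multiplication by the $n$-th power of the relevant minor, each such condition has coefficients in $\Lambda_{C\dev a'}$. This follows from Lemma \ref{exchange} and \eqref{twist}, applied to each $\xi^fw_{I_0}^a$. So the sum $\sum n_i^{e+1}$ of Lemma \ref{siegel} is at most
\[ C\ell^{e+1}\sum_{a'\in\cA}\Big(\frac{\dev a'}\ell\Big)^{e+r+1}\le C\lambda^{-(e+r+1)}\,\ell^{e+1}|\cA|. \]
Since $V\ell\ge\ell^{e+1}|\cA|/(2\,e!)$, Lemma \ref{siegel} applies once $\lambda$ exceeds a constant independent of $k$.
\end{proof}

\subsection{The auxiliary polynomial vanishes}
Fix $\lambda$ as in Lemma \ref{aux}. We show that for large $k$ and $m$ we have $P(x)=0$ for all $x\in\Sigma'$. Since the ideal of $\Sigma'$ is $\mathfrak p$ and $P\neq0$ in $F$, this contradiction will prove Proposition \ref{ode}.

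Suppose $P(x)\ne0$. Work at an index $\nu$, over the field $K'$ generated by $K(x)$ and $\C(B')$. The statements below hold for almost all $\nu$.

\emph{Two error terms.} Put
\[ \psi_b=\ord_bE+\max_i\max(0,-\ord_bv_i(x)). \]
An element of $\Lambda_j$ evaluated at $x$ has order at least $-j\psi_b$ at $b$. By \eqref{htder} and $\deg x\le Cs$, we have $\sum_b^*\psi_b\le Cs$.

Let $\rho_b$ be twice the order of the zero of $dt$ at the point of $B$ below $b$, and let $\rho_b=0$ if there is no zero. Then $\sum_b^*\rho_b\le8q$. Applying $\partial$ lowers orders by at most $1+\rho_b$. For $z\in\C[[\tau]]$ we have the better bound $\ord_b\partial^jz\ge-j\rho_b$.

\emph{The gain from positivity.} By \eqref{tangent}, the rule $du_i\mapsto(\theta_{ij}(x))_j$ defines a linear map from the generic fibre of $x^*\Omega_Y$ to $K'^r$. It is onto, because $J_{I_0}=1$. Let $\cQ$ be the image of $x^*\Omega_Y(\log D)$, a quotient bundle of rank $r$. With the notation of Lemma \ref{local}, put
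\[ \delta_b=\max_{I\subset T_b,\ |I|=r}\Big(\sum_{i\in I}\alpha_{b,i}-\ord_bJ_I(x)\Big). \]
By Lemma \ref{local}(2), every element of the stalk $(\det\cQ)_b\subset K'$ has order at least $-\delta_b$. So (P) gives
\begin{equation}\label{gain}
\sum\nolimits_b^*\delta_b\ \ge\ \frac{\deg\cQ}{[K':K]}\ \ge\ \varepsilon\deg x\ \ge\ \varepsilon\eta s.
\end{equation}

\emph{The local estimate.} Fix $b$, let $I$ attain the maximum defining $\delta_b$, and put $\alpha=(\alpha_{b,i})_{i\in I}$. Then $J_I(x)\neq0$, so $I$ is a basis. We claim that
\begin{equation}\label{est}
\ord_bP(x)\ge n\delta_b-C\ell\,(\psi_b+|\alpha|)-Cm\rho_b.
\end{equation}
Write $P$ as in \eqref{bal}. If $\alpha=0$, then $u_i(x)\in\C[[\tau]]$ for $i\in I$. Hence $\ord_bw_I^a(x)\ge-(\mu+1)m\rho_b$, and \eqref{est} follows.

If $\alpha\ne0$, then $b\mid S$, so $\sigma$ is a uniformizer of $B$ below $b$. Thus $\sigma^{-\alpha_i}u_i(x)\in\C[[\tau]]$, and
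\[ \ord_b\nabla_i^ju_i(x)\ge\alpha_i-j\rho_b,\qquad \ord_b\beta_{ip}\ge-p(1+\rho_b). \]
By \eqref{leib} and \eqref{drop}, each term of \eqref{twist} therefore satisfies
\[ \ord_b\,(c_{aa'}\widetilde w^{a'})(x)\ge\sum_{i\in I}\alpha_i|a|_i-(\mu+1)(\wt a-\wt a')-(\mu+1)m\rho_b. \]
By Lemma \ref{aux}(2),
\[ P=J_I^{-n}\sum_{a\text{ balanced}}p_a\sum_{m-\wt a'\le\ell(1+|\alpha|)}c_{aa'}\widetilde w^{a'}. \]
In every term of this sum, $\sum\alpha_i|a|_i\ge(n-\ell)|\alpha|$ and $\wt a-\wt a'\le\ell(1+|\alpha|)$. Since $|\alpha|\ge1/|G|$, we get \eqref{est}.

The exponent $\alpha$ may depend on $b$ and $\nu$, but this causes no difficulty. For $|\alpha|\ge m/\ell$ no term has been omitted from the last formula, which is then just \eqref{bal} combined with Leibniz's rule for the functions $u_i(x)$. So only finitely many identities need to be transferred from the ultraproduct.

\emph{The product formula.} Sum \eqref{est} over $b$, using \eqref{gain} and Lemma \ref{local}(3):
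\[ 0=\sum\nolimits_b^*\ord_bP(x)\ge(\varepsilon\eta n-C\ell)\,s-Cmq. \]
Now $n/\ell\to H_k/\lambda$ as $m\to\infty$, and $H_k\to\infty$. So we can fix $k$ and then $m$, independently of $x$, with $\varepsilon\eta n-C\ell\ge1$. Since $q_\nu/s_\nu\to0$, the displayed inequality fails for almost all $\nu$. This proves Proposition \ref{ode}. \qed

\section{Counting solutions}

\begin{proposition}\label{count}
Let $\Sigma$ be a set of $G$-maps with $S(x)\subset S$ and $\varphi_x=(1:f_1:\dots:f_M)$. Suppose that one nonzero $Q\in\overline K\{T\}$, of order and degree at most $c$, vanishes on all the $f_i$ for all $x\in\Sigma$. Put $h=q+s+2$. Then $|\Sigma|\le h^{O(1)}$, where the implied constant depends only on $c$ and $(Y,D,G,\mathcal L)$.
\end{proposition}

\begin{proof}
Call a first-order formula over the reals \emph{short} if it has $O(1)$ variables, free or bound, and involves $h^{O(1)}$ real polynomials of degree $h^{O(1)}$. By cylindrical algebraic decomposition \cite[Ch.~11]{BPR}, a set defined by a short formula is semialgebraic and has $h^{O(1)}$ connected components. If such a set is countable, it therefore has $h^{O(1)}$ points. We view projective spaces as real algebraic sets, with their chordal metrics.

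\emph{Step 1: initial values.} Put $Q_0=Q$. Let $Q_{j+1}$ be the partial derivative of $Q_j$ with respect to the highest derivative of $T$ occurring in it. After at most $c$ steps we reach a nonzero element of $\overline K$. So for each $f_i$ there is $j_i$ with $Q_{j_i}(f_i)=0$ and $Q_{j_i+1}(f_i)\neq0$. After splitting $\Sigma$ into $O(1)$ parts, we may assume that the $j_i$ do not depend on $x$.

The set $\Sigma$ is countable, by Lemma \ref{basic}. So we can choose $b_0\in B$ with the following properties:
\begin{itemize}
\item $\tau=t-t(b_0)$ is a local parameter;
\item the coefficients of $Q$ and all the $f_i$ are power series in $\tau$;
\item no $Q_{j_i+1}(f_i)$ vanishes at $b_0$;
\item distinct maps $\varphi_x$ have distinct values at $b_0$.
\end{itemize}
Let $z=(f_i^{(j)}(b_0))_{i\le M,\ j\le c}$ be the vector of initial values. Differentiating $Q_{j_i}(f_i)=0$ repeatedly gives
\[ f_i^{(j)}(b_0)=R_{ij}(z)/Z(z)^{2j},\qquad \deg R_{ij}=O(j+1). \]
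Here $Z(z)=\prod_iQ_{j_i+1}(f_i)(b_0)$, and the polynomials $R_{ij}$ and $Z$ do not depend on $x$. These formulas attach a formal arc in $B\times\PP^M$ to every $z\in\C^{M(c+1)}$ with $Z(z)\ne0$.

\emph{Step 2: recovering the graph.} Embed $B$ in $\PP^3$ with degree $O(q+1)$. By Lemma \ref{basic}, the graph of each $\varphi_x$ has degree at most some integer $\delta=O(h)$ in the Segre embedding. It is cut out, as a set, by forms of bidegree $(\delta,\delta)$. By B\'ezout's theorem, such a form vanishes on the graph if and only if it vanishes to order greater than $\delta^2$ at $b_0$.

For $Z(z)\ne0$, let $\Gamma_z\subset\PP^3\times\PP^M$ be the common zero set of the forms of bidegree $(\delta,\delta)$ that vanish to order greater than $\delta^2$ along the arc attached to $z$. If $z$ comes from $x\in\Sigma$, then $\Gamma_z$ is the graph of $\varphi_x$.

The condition $p\in\Gamma_z$ says that the rank of the matrix of vanishing conditions does not increase when we add the row given by evaluation at $p$. These matrices have size $h^{O(1)}$. After clearing denominators, their entries are polynomials in $(z,p)$ of degree $h^{O(1)}$. An upper bound on a rank is expressed by the vanishing of one sum of squared absolute values of minors. So ``$p\in\Gamma_z$'' is a short formula.

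\emph{Step 3: recognizing $G$-maps.} Call $z$ \emph{admissible} if $Z(z)\neq0$ and the following conditions hold.
\begin{enumerate}
\item[(a)] The set $\Gamma_z$ is the graph of a nonconstant map $\varphi^z:B\to Y/G$ sending $B\setminus S$ into $Y^\circ/G$.
\item[(b)] For each $b\in B\setminus S$ there is $\epsilon>0$ as follows. If $b'\in B$ has $0<\dist(b,b')<\epsilon$, and $y\ne y'$ are points of $Y$ over $\varphi^z(b')$, then for some integer $0\le j\le Ch$,
\[ \epsilon\dist(b,b')^j\le\dist(y,y')\le\epsilon^{-1}\dist(b,b')^j. \]
\end{enumerate}
This is a short formula, since the choice of $j$ is a disjunction of $O(h)$ cases.

If $z$ comes from $x\in\Sigma$, it is admissible. Indeed, at $b\notin S$ the local lifts $\gamma x$ are holomorphic, and two distinct lifts have an integral order of contact that is $O(\deg x)$.

Conversely, let $z$ be admissible. Then $\varphi^z$ is a morphism, because its graph is Zariski closed and $B$ is smooth. Suppose a lift to $Y$ were ramified at some $b\notin S$. In local coordinates on $Y$, this lift and its monodromy conjugate would differ to order exactly the first nonintegral exponent of its Puiseux expansion. That contradicts (b). So $\varphi^z$ comes from a $G$-map with bad set in $S$.

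By Lemma \ref{basic}, the set $\{\varphi^z(b_0):z\text{ admissible}\}$ is countable. It is defined by a short formula, so it has $h^{O(1)}$ points. The value at $b_0$ separates the maps $\varphi_x$, and each of them has at most $|G|$ lifts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) If $s\ge c(q+1)$, apply Propositions \ref{ode} and \ref{count} to each of the finitely many sets $U$. This gives the bound $(s+2)^{c(\eta)}$.

If $s<c(q+1)$, each coordinate $f$ of $\varphi_x$ has degree $O(q+1)$. It therefore satisfies a polynomial relation with $t$ of degree at most some $\delta=O(q+1)$ in each variable. The Wronskian of the monomials $t^iT^j$, for $0\le i,j\le\delta$, is a nonzero differential polynomial that vanishes on all such $f$. Its order and degree are bounded in terms of $q$. So Proposition \ref{count} gives a bound depending only on $q$ and $\eta$.

(2) If $S(x)=S$, then $\deg x\ge s/C$ by Lemma \ref{basic}, so (1) applies.

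(3) Fix a small $\eta>0$. The maps with $\deg x\ge\eta s$ are polynomial in number, by (1). The others have $|S(x)|\le C\eta s$. By (2), their number is at most
\[ C(q)(s+2)^c\sum_{j\le C\eta s}\binom sj. \]
The exponential growth rate of this expression tends to $0$ with $\eta$.
\end{proof}

\section{Moduli of curves}

In this section $n$ denotes a number of marked points, and $\chi=2g-2+n>0$. Let $f:X\to B'$ be a stable $n$-pointed family over a smooth projective curve, with sections $P_i$. Put $L=\omega_f(\sum P_i)$. We use three standard facts \cite{ACG,Cor}:
\begin{itemize}
\item $L$ is nef;
\item $\kappa=L^2$ is the degree on $B'$ of an ample class $\kappa_1$ on $\overline M_{g,n}$;
\item the logarithmic cotangent bundle of the stack $\overline{\mathcal M}_{g,n}$ pulls back to $f_*(\omega_f\otimes L)$.
\end{itemize}
The next lemma is of the type proved by Esnault and Viehweg \cite{EV}.

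\begin{lemma}\label{pos}
If $f$ is non-isotrivial with smooth generic fibre, every nonzero quotient bundle of $f_*(\omega_f\otimes L)$ has slope at least $\kappa/(2\chi(\chi+1))$.
\end{lemma}

\begin{proof}
The statement is compatible with finite base change. By the Barton--Kleiman criterion for nefness \cite[6.1.18, 6.2.12]{Laz}, it suffices to treat a quotient line bundle $\cQ$. Replace $X$ by its minimal resolution, which is crepant, and let $F$ be a fibre.

For rational $0<a<\kappa/(2\chi)$, the class $L-aF$ has positive square and positive degree on $F$. So it is big, and $L\equiv aF+Z$ with $Z$ an effective $\mathbb Q$-divisor. Put $\theta=1/(\chi+1)$. Since $Z\cdot F=\chi$, the horizontal components of $\theta Z$ have coefficients less than $1$. So the multiplier ideal $\mathcal J$ of $\theta Z$ is trivial on the generic fibre.

Suppose $\deg\cQ\le\theta a$. Then
\[ L-f^*\cQ-\theta Z\equiv(1-\theta)L+(\theta a-\deg\cQ)F \]
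is nef and big. Nadel vanishing \cite[9.4.8]{Laz} and the Leray spectral sequence give
\[ H^1\big(B',\ \Omega_{B'}\otimes\cQ^{-1}\otimes f_*(\omega_f\otimes L\otimes\mathcal J)\big)=0. \]
This sheaf maps to $\Omega_{B'}$ with torsion cokernel, so $H^1(\Omega_{B'})=0$, which is false. Hence $\deg\cQ>\theta a$. Now let $a$ tend to $\kappa/(2\chi)$.
\end{proof}

Let $Y^\circ$ be the moduli space of smooth $n$-pointed curves of genus $g\ge2$ with a symplectic level $3$ structure, and let $G=\mathrm{Sp}_{2g}(\Z/3)$. Then $Y^\circ$ is smooth and $Y^\circ/G=M_{g,n}$. The normalization $\overline Y$ of $\overline{\mathcal M}_{g,n}$ in $Y^\circ$ is a projective variety. For $n=0$ this is in \cite[\S3]{Del}, and the general case follows because the forgetful map is projective.

Take an equivariant log resolution $Y\to\overline Y$ by blow-ups over the boundary, and put $D=Y\setminus Y^\circ$. After also blowing up the strata of $D$ in order of increasing dimension, each component of $D$ is equal to or disjoint from each of its translates.

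This triple satisfies (P). Some multiple of $\kappa_1$, minus an effective divisor supported on $D$, is ample on $Y$. So $\deg x^*\mathcal L\le C\kappa$ for every curve $x$ not contained in $D$. Pullback of logarithmic forms gives a map $f_*(\omega_f\otimes L)\to x^*\Omega_Y(\log D)$ that is generically an isomorphism. Every quotient bundle of the target thus contains a quotient of the source of the same rank, and Lemma \ref{pos} applies.

A non-isotrivial $n$-pointed curve over $K$, with a level structure over $\overline K$, defines a $G$-map $x$. This map determines the pointed curve up to isomorphism over $\overline K$.

\begin{lemma}\label{badset}
The set $S(x)$ is contained in the set of places of bad reduction. Equality holds if the pointed curve has stable reduction everywhere, or if its geometric automorphism group is trivial.
\end{lemma}

\begin{proof}
At a place of good reduction, the level structure is unramified and $x$ avoids $D$. At a place of singular stable reduction, $x$ meets $D$.

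Finally, let $b\notin S(x)$. Then $x\in Y^\circ(\C[[\tau]])$. So there is a pointed curve over $\C((\tau))$ with good reduction that is geometrically isomorphic to ours. If there are no automorphisms, this isomorphism is unique, and so it is defined over $\C((\tau))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume that $S$ is exactly the set of places of bad reduction. The group $\Gamma=\Aut(X_{\overline K})$ has order at most $84(g-1)$. At most $(2g+2)|\Gamma|$ points of $X$ have a nontrivial stabilizer.

For every other $P\in X(K)$, the pointed curve $(X,P)$ has no automorphisms. It has bad reduction exactly at $S$, since $P$ extends to a section. By Lemma \ref{badset} with $n=1$, it gives a $G$-map with $S(x)=S$. At most $|\Gamma|$ points give the same $G$-map. Apply Theorem \ref{main}(2).
\end{proof}

It remains to count twists. Let $X/K$ have stable reduction over an open set $B^\circ\subset B$, and put $\Gamma=\Aut(X_{\overline K})$. The isomorphism scheme of two stable curves is finite and unramified \cite[Theorem 1.11]{DM}. Hence the Galois action on $\Gamma$ factors through $\pi_1(B^\circ)$, and any twist of $X$ with stable reduction over $B^\circ$ is split by an \'etale cover of $B^\circ$. Conversely, every cocycle of $\pi_1(B^\circ)$ in $\Gamma$ defines such a twist, by \'etale descent of the canonically polarized stable model. So these twists are classified by
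\begin{equation}\label{tw}
H^1(\pi_1(B^\circ),\Gamma).
\end{equation}
If $X$ is smooth over $B^\circ$, so are all of them.

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{badset} with $n=0$ and Theorem \ref{main}(2), the families in question lie in at most $C(s+2)^c$ geometric isomorphism classes. If there are no automorphisms, each class contains one family. In the semistable case, \eqref{tw} with $B^\circ=B$ shows that each class contains at most $(84(g-1))^{2q}$ families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
The first assertion is Theorem \ref{main}(3).

For $s\ge1$, the group $\pi_1(B\setminus S)$ is free of rank $2q+s-1$. So it has exactly $|\Gamma|^{2q+s-1}$ cocycles in $\Gamma$, and the set \eqref{tw} has between $|\Gamma|^{2q+s-2}$ and $|\Gamma|^{2q+s-1}$ elements. Summing over geometric classes gives $N(g,q,s)\le e^{o(s)}A(g,q)^s$. For the lower bound, fix $B$ and $X$ with $|\Gamma|=A(g,q)$, and let $S$ be any set containing the places of bad reduction. The twists of $X$ give $N(g,q,s)\ge A(g,q)^{2q+s-2}$ for large $s$.

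We now estimate $A(g,q)$. The orbifold $X_{\overline K}/\Gamma$ is hyperbolic. It is not a line with three orbifold points, since $X$ would then be isotrivial. Its Euler characteristic is therefore at most $-1/6$, the value for the signature $(2,2,2,3)$. Hence $|\Gamma|\le12(g-1)$.

The curve $y^2=x^{2g+2}+tx^{g+1}+1$ has at least $4g+4$ automorphisms. The quartic
\[ x^4+y^4+z^4+t(x^2y^2+y^2z^2+z^2x^2)=0 \]
has at least $24$. Both are non-isotrivial, because they have singular stable fibres at $t=-2$. Both can be pulled back to any $B$. Thus $A(g,q)\ge4g+4$, $A(2,q)=12$ and $A(3,q)=24$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Take $Y=\PP^1$, $D=\{0,1,\infty\}$ and $G=1$. Then $\Omega_Y(\log D)=\mathcal O(1)$, so (P) holds. The solutions $u$ are exactly the $G$-maps with bad set in $S$. Apply Theorem \ref{main}(3).
\end{proof}

\end{document}
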